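\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{The Yamabe flow of higher order through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<\gamma<n/2$ the parabolic Yamabe flow of order $2\gamma$, which for $\gamma=2$ is the $Q$-curvature flow in dimension $n\geq5$, has no maximum principle, and its smooth solutions can break down. Assuming only that the conformally covariant operator and its Green's function are positive, we continue the flow for all time as a flow of possibly degenerate metrics. We prove that every such continuation is smooth and nondegenerate after a finite time, and that its curvature tends uniformly to a constant. If $1<\gamma\leq2$ and the classical Yamabe constant is positive, the flow converges smoothly from every initial metric. For larger $\gamma$ it does so under a condition on test functions, which holds for instance on the sphere.
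\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hamilton proposed to solve the Yamabe problem by deforming a metric conformally, with speed given by the deviation of its scalar curvature from the mean. The convergence of this flow was established through the works of Chow \cite{Chow}, Ye \cite{Ye}, Schwetlick and Struwe \cite{SS} and Brendle \cite{B1,B2}. The parabolic maximum principle enters at the first step of this theory, where it keeps the conformal factor positive.

Graham and Zworski \cite{GZ} placed the conformal Laplacian in a family of conformally covariant operators $P_\gamma^g$ of order $2\gamma\in(0,n)$, defined on the conformal infinity $M^n$ of a Poincar\'e--Einstein manifold. For integer $\gamma$ these are the GJMS operators \cite{GJMS}, which need no filling, and $P_2^g$ is the Paneitz operator. The corresponding curvature is $R=R^g_\gamma=P_\gamma^g(1)$. For the problem of making it constant by elliptic methods, see \cite{GQ,KMW,GM,MV}.

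Throughout, $(M,g_0)$ is closed and connected, $1<\gamma<n/2$, and $M$ is a conformal infinity as above if $\gamma$ is not an integer. Put $P=P_\gamma^{g_0}$ and $p=\frac{n+2\gamma}{n-2\gamma}$. The metric $g=u^{\frac4{n-2\gamma}}g_0$ has curvature $R=u^{-p}Pu$ and energy
\[
E(u)=\frac{\int_M uPu\,d\mu_0}{\big(\int_M |u|^{p+1}d\mu_0\big)^{2/(p+1)}}.
\]
We write $Y=\inf E$, and $Y_*$ for the same constant on the round sphere. For metrics of unit volume the flow is
\begin{equation}\label{flow}
\p_tu=(s-R)u,\qquad\text{that is,}\qquad \tfrac1p\p_tu^p+Pu=su^p,\qquad s=E(u).
\end{equation}

In the range $0<\gamma<1$ this flow was introduced on the sphere by Jin and Xiong \cite{JX}, and on other manifolds by Daskalopoulos, Sire and V\'azquez \cite{DSV}. Chan, Sire and Sun \cite{CSS} proved convergence under a positive mass hypothesis and a bound on the initial energy. An-Lacroix, Chan and Ho \cite{ACH} removed the bound. The range $\gamma>1$ was left as an open problem in \cite{CSS}, for lack of a maximum principle and of a parabolic theory. For the Paneitz operator, Gursky and Malchiodi \cite{GM} went around this difficulty by replacing \eqref{flow} with the integral flow $\p_tu=-u+c(t)P^{-1}(u^p)$. Its convergence was proved by Gong, Lee and Wei \cite{GLW}; see also \cite{Xiong}. As far as we know, the long time behavior of the parabolic flow of higher order from general initial data has been determined only in the critical dimension $n=2\gamma$, starting with \cite{B0}. There the conformal factor is an exponential and its sign is not at issue.

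Here we treat \eqref{flow} itself, under the usual hypothesis of the elliptic theory:
\begin{equation}\tag{H}\label{H}
P\text{ is positive definite and its Green's function }G(x,y)\text{ is positive.}
\end{equation}
Smooth solutions need not exist for all time, even on the round sphere (Proposition \ref{sing}), so we allow the metric to degenerate. Let
\[
\cM=\Big\{u\in H^\gamma(M):\ u\geq0,\ \int_Mu^{p+1}d\mu_0=1\Big\}.
\]
A \emph{weak flow} is a map $u:[0,\infty)\to\cM$, locally bounded in $H^\gamma$, such that $u^{(p+1)/2}\in H^1_{\rm loc}([0,\infty);L^2)$ and, for almost every $t$,
\begin{equation}\label{weak}
\nu:=\tfrac1p\p_tu^p+Pu-su^p\geq0,\qquad\langle\nu,u\rangle=0,
\end{equation}
where $s=E(u)$. The measure $\nu$ is a reaction which lives where the metric has collapsed, and elsewhere \eqref{weak} is \eqref{flow}. Formally, this is the gradient flow of $E$ on the completion of the conformal class in its $L^2$ metric.

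\begin{thm}\label{exist}
Assume \eqref{H}. Every $u_0\in\cM$ is the initial value of a weak flow. Every weak flow is continuous in $H^\gamma$ and has nonincreasing energy. It agrees with a smooth positive solution of \eqref{flow} having the same initial value for as long as that solution exists.
\end{thm}

Our main result is that each singularity costs a definite amount of energy, so that singularities eventually cease.

\begin{thm}\label{smooth}
Assume \eqref{H}. Given $E_0,\delta>0$ there is $\eta>0$ with the following property. If a weak flow has $s(0)\leq E_0$ and
\[
s(t-2/Y)-s(t+2/Y)\leq\eta
\]
for some $t\geq2/Y$, then it is smooth and positive on all of $M$ at times near $t$, and $|R-s|\leq\delta$ at time $t$.

In particular, every weak flow is a smooth positive solution of \eqref{flow} on $M\times[T,\infty)$ for some finite $T$, and its curvature tends uniformly to a positive constant as $t\to\infty$.
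\end{thm}

This requires no assumption on the mass or on the energy, and it holds even if volume concentrates as $t\to\infty$. To exclude concentration we need an inequality for a single bubble. Let $b(\xi)=\alpha_{n,\gamma}(1+|\xi|^2)^{-\frac{n-2\gamma}2}$ solve $(-\Delta)^\gamma b=b^p$ on $\R^n$, and put
\[
b_{x,\eps}=\alpha_{n,\gamma}\Big(\frac{\eps}{\eps^2+d(x,\cdot)^2}\Big)^{\frac{n-2\gamma}2}.
\]
\begin{enumerate}
\item[(A)] Every point of $M$ has a neighborhood $O$ for which there are functions $u_{x,\eps}\in H^\gamma(M)$, defined for $x\in O$ and $0<\eps<\eps_0$ and depending continuously on $(x,\eps)$ in $L^{p+1}$, such that $E(u_{x,\eps})\leq Y_*$ and $u_{x,\eps}-b_{x,\eps}\to0$ in $L^{p+1}$ as $\eps\to0$, uniformly in $x$.
\end{enumerate}

\begin{thm}\label{conv}
Assume \eqref{H} and {\rm(A)}. Then every weak flow converges in $C^\infty(M)$ to a positive function, which defines a metric of constant curvature $R_\gamma$. Under \eqref{H}, condition {\rm(A)} holds in each of the following cases.
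\begin{enumerate}
\item $1<\gamma\leq2$, and $[g_0]$ contains a metric of positive scalar curvature.
\item $\gamma$ is arbitrary and $P$ is the operator of the round sphere.
\item $\gamma$ is arbitrary, $M$ is locally conformally flat, and the mass is positive in this sense: near each point, in a flat conformal metric, the Green's function exceeds that of $(-\Delta)^\gamma$ on $\R^n$ by at least a positive constant.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $1<\gamma\leq2$, $n\geq4$ and $n>2\gamma$. Suppose that some metric in $[g_0]$ has positive scalar curvature and $R_\gamma\geq0$, $R_\gamma\not\equiv0$. Then every weak flow in $[g_0]$, of any initial energy, is smooth after a finite time and converges smoothly to a metric of constant curvature $R_\gamma$.
\end{cor}

\begin{remark}
We do not know whether weak flows are unique past the first singular time. The results above apply to all of them. For $\gamma>2$, convergence is conditional on (A) outside cases (2) and (3). The proof shows that (A) is not needed once $s(t)<Y_*$.
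\end{remark}

\begin{remark}
Hypothesis \eqref{H} holds on the sphere for every $\gamma$, and on Einstein manifolds of positive scalar curvature for every integer $\gamma$ (see \cite{MV}). For $\gamma=3$ its second half does not follow from the first \cite{GLiW}.
\end{remark}

Theorem \ref{smooth} resembles Leray's eventual regularity for the Navier--Stokes equations \cite{Leray}. The curvature estimates of \cite{CSS} cannot be used for it, since the Stroock--Varopoulos inequality fails when $\gamma>1$. Instead we compare the weak flow with a regular solution, using a relative entropy as in \cite{Daf}, and we repeatedly replace the low modes of the regular solution by those of the weak one. The replacement is borrowed from the theory of determining modes and data assimilation \cite{FP,HOT}. We let the number of modes grow and the time step shrink, so that the two solutions meet in finite time. All the estimates are conformally invariant, and so they are not affected by bubbling. The proof of Theorem \ref{conv} follows Brendle's scheme \cite{B1}, except that positive eigenfunctions take the place of his estimates on the interaction between bubbles. Case (1) rests on a sharp inequality between $R_\gamma$ and the scalar curvature, proved in the appendix.

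\section{Preliminaries and technical tools}

Integrals are over $M$ with respect to $d\mu_0$ unless indicated otherwise. We write $\|u\|^2=\int uPu$, $\|\cdot\|_*$ for the dual norm on $H^{-\gamma}$, $\|\cdot\|_r$ for the $L^r$ norm, $q=\frac{p+1}p$, and $G=P^{-1}$. The operator $P$ is a self-adjoint pseudodifferential operator which differs from $(-\Delta_{g_0})^\gamma$ by one of lower order \cite{GZ}. Hence $G(x,y)$ is asymptotic on the diagonal to the kernel of $(-\Delta)^{-\gamma}$ on $\R^n$, and by \eqref{H}
\begin{equation}\label{green}
C^{-1}d(x,y)^{2\gamma-n}\leq G(x,y)\leq Cd(x,y)^{2\gamma-n}.
\end{equation}
The Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{hls}
\|G(Vy)\|_r\leq C_r\|V\|_{n/2\gamma}\|y\|_r,\qquad\tfrac{p+1}2<r<\infty.
\end{equation}
Recall that $\int_{\R^n}b^{p+1}=Y_*^{n/2\gamma}$, and put $U_{x,\eps}=G(b_{x,\eps}^p)$.

\begin{lem}\label{bubble}
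For small $\eps$ we have $C^{-1}b_{x,\eps}\leq U_{x,\eps}\leq Cb_{x,\eps}$, and $\|U_{x,\eps}-b_{x,\eps}\|_{p+1}\to0$ as $\eps\to0$. If $r>\frac n{2\gamma}$, then
\[
G(b_{x,\eps}^p|h|)\leq C_r\,b_{x,\eps}\Big(\int|h|^rb_{x,\eps}^{p+1}\Big)^{1/r}.
\]
\end{lem}

\begin{proof}
Let $\sigma=\frac{(n-2\gamma)r}{r-1}<n$. By \eqref{green} and H\"older's inequality, the last assertion reduces to
\[
\int d(y,z)^{-\sigma}\,\eps^{n-\sigma}(\eps+d(x,z))^{\sigma-2n}\,d\mu_0(z)\leq C(\eps+d(x,y))^{-\sigma}.
\]
This follows by separating the region $2d(y,z)\leq\eps+d(x,y)$ from its complement. Taking $h=1$ gives the upper bound on $U_{x,\eps}$, and integrating only over $B_\eps(x)$ gives the lower bound. The convergence follows by rescaling and dominated convergence.
\end{proof}

A \emph{frame} is a sequence $(x_j,\eps_j)$ with $\eps_j\to0$. The \emph{limit in this frame} of a bounded sequence $w_j$ in $H^\gamma$ is the weak limit, along a subsequence, of $\eps_j^{(n-2\gamma)/2}w_j(\exp_{x_j}(\eps_j\xi))$. The convergence is strong in $L^2_{\rm loc}$. For bounded sequences in $L^q$ we use the factor $\eps_j^{(n+2\gamma)/2}$. If $f_j$ is bounded in $L^q$ and has limit $f$ in a frame, then $Gf_j$ has limit $(-\Delta)^{-\gamma}f$, by the asymptotics of $G$. Two frames are \emph{orthogonal} if
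\[
\frac{\eps_j}{\eps_j'}+\frac{\eps_j'}{\eps_j}+\frac{d(x_j,x_j')^2}{\eps_j\eps_j'}\to\infty.
\]
The next lemma is a version of Struwe's global compactness theorem; compare \cite{PP}.

\begin{lem}\label{struwe}
Let $u_j\geq0$ be bounded in $H^\gamma$, with $\|Pu_j-u_j^p\|_*\to0$. Along a subsequence there are a smooth solution of $Pu_\infty=u_\infty^p$, either positive or zero, and $L\geq0$ pairwise orthogonal frames $(x_{i,j},\eps_{i,j})$, such that
\[
\Big\|u_j^p-u_\infty^p-\sum_{i=1}^Lb_{x_{i,j},\eps_{i,j}}^p\Big\|_q+\Big\|u_j-u_\infty-\sum_{i=1}^LU_{x_{i,j},\eps_{i,j}}\Big\|\to0.
\]
\end{lem}

\begin{proof}
We have $u_j=G(u_j^p)+o(1)$ in $H^\gamma$. The weak limit therefore solves $u_\infty=G(u_\infty^p)$. It is positive or zero by \eqref{green}, and smooth by the usual bootstrap from \eqref{hls}. Likewise the limit of $u_j$ in any frame is a nonnegative $L^{p+1}$ solution of $v=(-\Delta)^{-\gamma}v^p$. By \cite{CLO,Li} it is zero or a translate and dilate of $b$.

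Suppose that $L$ orthogonal frames with limit $b$ have been found, and let $r_j=u_j-u_\infty-\sum U_{x_{i,j},\eps_{i,j}}$. Then $r_j$ tends weakly to zero on $M$ and in each of these frames. If $\|r_j\|_{p+1}\not\to0$, then by \cite{Gerard}, applied in charts, $r_j$ has a nonzero limit in some frame. This frame is orthogonal to the previous ones, so $u_j$ has the same limit in it, which is $b$ after an adjustment of the frame. Since $LY_*^{n/2\gamma}\leq\liminf\int u_j^{p+1}$, the process stops. Then $\|r_j\|_{p+1}\to0$, which with orthogonality gives the first limit. Applying $G$ gives the second.
\end{proof}

We shall use several normalizations of the flow. For a locally bounded function $a(t)$, a \emph{weak solution with coefficient $a$} is defined like a weak flow, but on any time interval, without the volume constraint, and with $a$ in place of $s$ in \eqref{weak}. If $\lambda(t)>0$ is locally Lipschitz, the substitution
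\begin{equation}\label{rescale}
\tilde u=\lambda u,\qquad d\tilde t=\lambda^{p-1}dt,\qquad\tilde a=\lambda^{-p}(\lambda'+a\lambda)
\end{equation}
takes weak solutions to weak solutions. We put
\[
\rho=u^{\frac{p+1}2},\qquad Z=\tfrac2{p+1}\p_t\rho.
\]
Then $\frac1p\p_tu^p=u^{\frac{p-1}2}Z$ lies in $L^2_{\rm loc}(L^q)$, so $\nu(t)\in H^{-\gamma}$ and the pairing in \eqref{weak} makes sense. We always take $\rho$ continuous in $L^2$. Then $u$ is continuous in $L^{p+1}$ and weakly continuous in $H^\gamma$.

\begin{lem}\label{energy}
A weak solution is continuous in $H^\gamma$, and $e=\frac12\|u\|^2$ is locally absolutely continuous with $e'=\int(a\rho-Z)Z$. In particular a weak flow satisfies
\begin{equation}\label{diss}
s'=-2\|Z\|_2^2.
\end{equation}\end{lem}

\begin{proof}
For almost every $t$ and every $t'$ we have $\langle\nu(t),u(t')-u(t)\rangle\geq0$. Hence
\begin{equation}\label{convex}
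e(t')-e(t)\geq\langle Pu(t),u(t')-u(t)\rangle\geq\int(a\rho-Z)(t)\,\vartheta\,\big(\rho(t')-\rho(t)\big),
\end{equation}
where
\[
\vartheta=\frac{u(t)^{(p-1)/2}(u(t')-u(t))}{\rho(t')-\rho(t)}\in[0,1].
\]
Take $t'=t\pm h$, divide by $h$, and let $h\to0$. On $\{u>0\}$ we have $\vartheta\to\frac2{p+1}$ in measure, while $a\rho-Z=0$ almost everywhere on $\{u=0\}$. The two signs give the formula for $e'$ in distributions. So $e$ agrees almost everywhere with an absolutely continuous function $\tilde e$, and $e\leq\tilde e$ everywhere by lower semicontinuity.

Now average \eqref{convex} over $t$ in an interval $J$ with endpoint $t'$. The right side is at least $-C\int_J(1+\|Z\|_2^2)dt$. Shrinking $J$ gives $e(t')\geq\tilde e(t')$. Thus $\|u\|$ is continuous, and with it $u$. For a weak flow $\int\rho Z=0$.
\end{proof}

The positivity of $G$ lets us control the reaction $\nu$.

\begin{lem}\label{slope}
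A weak flow satisfies $\|Pu-su^p\|_*\leq C\|Z\|_2$ for almost every $t$.
\end{lem}

\begin{proof}
Let $F=u^{(p-1)/2}Z$, so that $\|F\|_*\leq C\|F\|_q\leq C\|Z\|_2$. Pair the identity $u=sG(u^p)+G\nu-GF$ with $\nu$. Since $\langle\nu,u\rangle=0$ and $\langle\nu,G(u^p)\rangle\geq0$, we get $\|\nu\|_*^2\leq\langle\nu,GF\rangle$. Hence $\|\nu\|_*\leq\|F\|_*$. Finally $Pu-su^p=\nu-F$.
\end{proof}

For $u\geq0$ and $v>0$ define the relative entropy
\[
\cD(u,v)=\int\Big(\frac{u^{p+1}}{p+1}-\frac{u^pv}p+\frac{v^{p+1}}{p(p+1)}\Big).
\]
If $u=v(1+w)$, the integrand is $v^{p+1}\int_0^w(1+\tau)^{p-1}\tau\,d\tau$. Thus, with constants depending only on $p$,
\begin{equation}\label{entropy}
\cD(u,v)\asymp\int v^{p-1}(u-v)^2+\int|u-v|^{p+1}.
\end{equation}

\begin{lem}\label{stab}
Let $u$ be a weak solution with coefficient $a$. Let $v>0$ be $C^1$ in time with values in $C(M)$, and solve $\frac1p\p_tv^p+Pv=av^p$. Then
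\[
\frac d{dt}\cD(u,v)+\|u-v\|^2\leq C(p)\big(|a|+\|\p_tv/v\|_\infty\big)\cD(u,v).
\]
\end{lem}

\begin{proof}
Direct differentiation gives
\[
\frac d{dt}\cD(u,v)=\frac1p\int(u-v)\,\p_t(u^p-v^p)-\frac1p\int\big(u^p-v^p-pv^{p-1}(u-v)\big)\p_tv.
\]
The first term equals $-\|u-v\|^2+a\int(u^p-v^p)(u-v)-\langle\nu,v\rangle$, and $\langle\nu,v\rangle\geq0$. For $w\geq-1$, both $((1+w)^p-1)w$ and $(1+w)^p-1-pw$ lie between $0$ and $C(w^2+|w|^{p+1})$. Now use \eqref{entropy}.
\end{proof}

\section{Long time existence and singularities}

\begin{proof}[Proof of Theorem \ref{exist}]
We first construct a weak solution with coefficient $0$ by an implicit scheme, as in \cite{AL}. Given a step $h>0$ and $u_i\geq0$, let $u_{i+1}$ minimize the strictly convex functional
\[
\frac{ph}2\|u\|^2+\frac1{p+1}\int u^{p+1}-\int u_i^pu
\]
over nonnegative $u\in H^\gamma$. Then $\nu_{i+1}=\frac1{ph}(u_{i+1}^p-u_i^p)+Pu_{i+1}$ is nonnegative and $\langle\nu_{i+1},u_{i+1}\rangle=0$. Pair $\nu_{i+1}$ first with $u_{i+1}-u_i$, and then with $u_{i+1}$, using Young's inequality. This gives
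\begin{gather}
\frac ch\|\rho_{i+1}-\rho_i\|_2^2+\|u_{i+1}\|^2\leq\|u_i\|^2,\label{d1}\\
\int u_{i+1}^{p+1}+(p+1)h\|u_{i+1}\|^2\leq\int u_i^{p+1}.\label{d2}
\end{gather}
By \eqref{d1}, the piecewise constant interpolants $u^h$ are bounded in $H^\gamma$ and satisfy $\|\rho^h(t)-\rho^h(t')\|_2\leq C(|t-t'|+h)^{1/2}$. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges to some $u\geq0$ in $L^r(M)$ for every $r<p+1$, locally uniformly in time. The limit is bounded in $H^\gamma$ and has $u(0)=u_0$, $\p_t\rho\in L^2(L^2)$ and $\nu=\frac1p\p_tu^p+Pu\geq0$. By \eqref{d2} and lower semicontinuity,
\[
(p+1)\int_0^T\langle\nu,u\rangle\,dt=\int u(T)^{p+1}-\int u_0^{p+1}+(p+1)\int_0^T\|u\|^2dt\leq0.
\]
Hence $\langle\nu,u\rangle=0$, and $u$ is a weak solution.

On the interval where $u\neq0$, apply \eqref{rescale} with $\lambda=\|u\|_{p+1}^{-1}\geq1$. Since $\lambda'=\lambda^{p+2}\|u\|^2$, we obtain $\tilde a=\|\tilde u\|^2=s$ and $d\log\lambda/d\tilde t=s\leq s(0)$, by \eqref{diss}. If $\tilde t$ stayed bounded, so would $\lambda$. Then $u$ would never vanish identically and $\tilde t\geq t$ would be unbounded. So $\tilde u$ is a weak flow on $[0,\infty)$.

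Continuity and monotonicity of the energy are in Lemma \ref{energy}. For the last assertion, transform both solutions to coefficient $0$ with $\lambda(0)=1$, and apply Lemma \ref{stab} and Gronwall's inequality.
\end{proof}

The following result shows that weak flows cannot be avoided. It is not used later.

\begin{prop}\label{sing}
Assume \eqref{H}. For every $T>0$ there is an open dense subset of $\cM$, in the $H^\gamma$ topology, containing no initial value of a smooth positive solution of \eqref{flow} on $[0,T]$.
\end{prop}

\begin{proof}
Call $u_*\in\cM$ \emph{pinned} if $Pu_*=\nu_*+u_*^{(p-1)/2}h$ with $h\in L^2$, $\nu_*\geq0$, $\nu_*\neq0$ and $\langle\nu_*,u_*\rangle=0$.

Suppose that $u_*$ is pinned and that smooth positive solutions $u_k$ on $[0,T]$ have $u_k(0)\to u_*$. As in \eqref{convex}, $\|u\|^2\geq\|u_*\|^2-2\|h\|_2\|\rho-\rho_*\|_2$ for all $u\geq0$. By \eqref{diss}, the distance $d_k=\|\rho_k(t)-\rho_k(0)\|_2$ then satisfies $d_k^2\leq Ct(d_k+o(1))$, so $\limsup_kd_k\leq Ct$. Test \eqref{flow} with a smooth function $\varphi$, average over $[0,t]$, and let $k\to\infty$ and then $t\to0$. Since $|u^p-\tilde u^p|\leq C(u+\tilde u)^{(p-1)/2}|\rho-\tilde\rho|$, we find
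\[
|\langle Pu_*,\varphi\rangle|\leq C\|u_*^{(p-1)/2}\varphi\|_2.
\]
So $\nu_*=u_*^{(p-1)/2}h'$ with $0\leq h'\in L^2$, and $\langle\nu_*,u_*\rangle=0$ forces $\nu_*=0$. This is a contradiction. It remains to show that pinned functions are dense.

Because $n>2\gamma$, each element of $\cM$ is an $H^\gamma$ limit of smooth functions $\psi_0\geq0$ having a single zero $x_0$, which is nondegenerate. Fix such a $\psi_0$, a smooth $\zeta\geq0$, $\zeta\not\equiv0$, supported away from $x_0$, and $\beta\in(2,2\gamma)$. Let $\chi_r$ be a cutoff function equal to $1$ on $B_r(x_0)$ and supported in $B_{2r}(x_0)$. Put
\[
\psi=\psi_0-G(\chi_rP\psi_0)-r^\beta G\zeta.
\]
The second term is $O(r^{2\gamma})$ uniformly. So for small $r$ we have $\psi(x_0)<0$, $P\psi=0$ on $B_r(x_0)$, and $\psi\geq cr^2$ outside this ball. Also $\psi\to\psi_0$ in $H^\gamma$ as $r\to0$.

Let $u_*$ be the nonnegative function nearest to $\psi$ in the norm $\|\cdot\|$. Then $\nu_*=P(u_*-\psi)$ is nonnegative and nonzero, and $\langle\nu_*,u_*\rangle=0$. Moreover $u_*=\psi+G\nu_*\geq cr^2$ on the support of $P\psi$. Hence the normalization of $u_*$ is pinned, and $\|u_*-\psi_0\|\leq\|\psi-\psi_0\|$.
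\end{proof}

\section{Eventual smoothness}

Fix an integer $m\geq3$ with $\theta:=\frac1{2(m-2)}<\frac{2\gamma}n$. Let $\bar v>0$ be a continuous function with $P\bar v$ continuous. The corresponding conformal metric has
\[
d\bar\mu=\bar v^{p+1}d\mu_0,\qquad\bar P\phi=\bar v^{-p}P(\bar v\phi),\qquad\bar G\phi=\bar v^{-1}G(\bar v^p\phi),\qquad\bar R=\bar P1.
\]
The operator $\bar P$ is positive and self-adjoint on $L^2(d\bar\mu)$, with inverse $\bar G$. We write $|\cdot|_r$ for the norm of $L^r(d\bar\mu)$.

\begin{prop}\label{epsreg}
For every $K_0$ there are $\eps_*>0$ and $C_*$, depending only on $n,\gamma,Y,K_0$, such that the following holds for $0<\eps\leq\eps_*$. Suppose that
\[
\bar\mu(M)\leq K_0,\qquad|\bar G\phi|_\infty\leq K_0|\phi|_{1/\theta}\ \text{ for all }\phi,\qquad|\bar R-1|_{1/\theta}\leq\eps.
\]
Let $u$ be a weak solution with coefficient $1$ on $[2,4]$ such that $\|u(2)-\bar v\|_{p+1}\leq\eps$. Then $u$ is smooth and positive on $M\times(3,4)$, and there
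\[
|u/\bar v-1|+|R-1|\leq C_*\eps.
\]
For fixed $\bar v$, all derivatives of $u$ are bounded on compact subsets of $M\times(3,4)$ independently of $u$.
\end{prop}

\begin{proof}
In Steps 1 and 2, the constants $C$ depend only on $n,\gamma,Y,K_0$.

\emph{Step 1. Regular solutions near $\bar v$.} Write $(1+\psi)^p=1+p(\psi+N(\psi))$ and $D=\p_t-p$. The function $v=\bar v(1+\psi)$ solves $\frac1p\p_tv^p+Pv=v^p$ exactly when
\begin{equation}\label{psi}
(D+\bar P)\psi+DN(\psi)=1-\bar R.
\end{equation}
We solve this equation in a space whose norm involves no spatial derivatives.

Put $1/r_k=\theta\max\{k-2,0\}$, so that $r_0=r_1=r_2=\infty$ and $r_m=2$. When the exponent is infinite we use the space $C(M)$. By symmetry, $\bar G$ is also bounded from $L^1$ to $L^{1/(1-\theta)}$. Interpolation and the volume bound give
\begin{equation}\label{gain}
|\bar G\phi|_{r_k}\leq C|\phi|_{r_{k+1}}\quad(0\leq k<m),\qquad\text{hence}\qquad|\phi|_\infty\leq C|\bar P^m\phi|_2.
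\end{equation}
Let $X$ consist of the functions on $M\times(-\infty,4]$ which vanish for $t\leq0$ and have finite norm
\[
\|\psi\|_X=\sum_{k=0}^m\Big(\int_0^4|\p_t^k\psi|_{r_k}^2dt\Big)^{1/2}.
\]
For $k<m$ we have $\sup_t|\p_t^k\psi|_{r_{k+1}}\leq C\|\psi\|_X$. In particular the norm controls $\psi$ and $\p_t\psi$ uniformly. Since $1/r_{k+1}+1/r_l\leq1/r_{k+l}$ for $k,l\geq1$, the Leibniz rule gives $\|\psi\psi'\|_X\leq C\|\psi\|_X\|\psi'\|_X$. As $N$ is a convergent power series starting at order two, for small $\psi,\psi'\in X$ we have
\begin{equation}\label{N}
N(\psi)-N(\psi')=\beta\,(\psi-\psi'),\qquad\|\beta\|_X\leq C(\|\psi\|_X+\|\psi'\|_X).
\end{equation}

Define
\[
SF(t)=\int_0^te^{-(t-t')(\bar P-p)}F(t')\,dt',\qquad T=SD=1-\bar PS.
\]
By the spectral theorem and Young's inequality for convolutions, $S$ and $T$ are bounded on $L^2((0,t);L^2(d\bar\mu))$, uniformly for $t\leq4$. They commute with $\p_t$. Moreover
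\[
SF=\bar G(F-DSF),\qquad TF=\bar GD(F-TF).
\]
Start from the $L^2$ bound for $k=m$, and use these identities and \eqref{gain} to descend in $k$. We find that $S$ and $T$ are bounded on $X$, and that $\|SF\|_X\leq C\|F\|_{H^m_t(L^{1/\theta})}$ if $F$ vanishes for $t\leq0$.

By \eqref{N} and the contraction principle, for each small $\ell\in X$ the equation
\[
\psi=\ell-TN(\psi)
\]
has a unique small solution $\psi=\Psi(\ell)$. The map $\Psi$ is $2$-Lipschitz and $\Psi(0)=0$. The function $\Psi(\ell)$ solves \eqref{psi} on every time interval on which
\begin{equation}\label{ell}
(D+\bar P)\ell=1-\bar R.
\end{equation}

\emph{Step 2. A regular solution which meets $u$.} Fix $\kappa\in(0,1)$ with $2^{2m(p+1)}\kappa^{p-1}\leq\frac12$. Then also $2^{2m}\kappa<1$. We shall choose $K\geq1$ large, then $\eta>0$ small, and finally $\eps_*$. We construct times $t_i\in[2,3-2^{-i}]$, nondecreasing in $i$, and functions $\ell_i\in X$ such that, with $\psi_i=\Psi(\ell_i)$ and $v_i=\bar v(1+\psi_i)$,
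\begin{equation}\label{ind}
\|\ell_i\|_X\leq\eta,\qquad\ell_i\text{ solves \eqref{ell} on }[t_i,4],\qquad\cD(u(t_i),v_i(t_i))\leq\eps_i^2,
\end{equation}
where $\eps_i=\kappa^i\eps_0$.

Let $\chi$ be a smooth function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $t_0=2$ and $\ell_0=S(\chi(t)(1-\bar R))$. Then $\|\ell_0\|_X\leq C\eps$, and by \eqref{entropy}, \eqref{ind} holds for $i=0$ with $\eps_0=C\eps$.

Assume \eqref{ind}. Lemma \ref{stab} gives
\[
\sup_{[t_i,4]}\cD(u,v_i)+\int_{t_i}^4\|u-v_i\|^2dt\leq C\eps_i^2.
\]
We can therefore choose $t_{i+1}\in[t_i,t_i+2^{-i-1}]$ so that $w=(u-v_i)(t_{i+1})/\bar v$ satisfies
\[
|w|_2\leq C\eps_i,\qquad Y|w|_{p+1}^2\leq\int w\bar Pw\,d\bar\mu\leq C2^i\eps_i^2.
\]
Let $\Lambda_i=K2^i$, and let $\phi$ be the projection of $w$ onto the eigenspaces of $\bar P$ with eigenvalue at most $\Lambda_i$. Then $|\phi|_2\leq C\eps_i$ and $|w-\phi|_2^2\leq CK^{-1}\eps_i^2$. Set $\ell_{i+1}=\ell_i+\zeta$, where
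\[
\zeta(t)=\chi\big(1+\Lambda_i(t-t_{i+1})\big)\,e^{-(t-t_{i+1})(\bar P-p)}\phi.
\]
Then $\zeta(t_{i+1})=\phi$, and $\ell_{i+1}$ solves \eqref{ell} on $[t_{i+1},4]$. By \eqref{gain},
\begin{equation}\label{zeta}
\|\ell_{i+1}-\ell_i\|_X\leq C\Lambda_i^{2m}\eps_i.
\end{equation}
The sum of the right sides over all $i$ is at most $CK^{2m}\eps$. So $\|\ell_{i+1}\|_X\leq\eta$ if $\eps_*$ is small.

We next check that $y=\psi_{i+1}-\psi_i$ is close to $\phi$ at time $t_{i+1}$, with no loss in $\Lambda_i$. By \eqref{N}, $y=\zeta-T(\beta y)$ with $|\beta|+|\p_t\beta|\leq C\eta$. For $k=0,1$, let $[f]_k$ be the norm of $\p_t^kf$ in $L^2((0,t_{i+1});L^2(d\bar\mu))$. Then $[y-\zeta]_k\leq C\eta[y]_k$, and hence
\[
[y-\zeta]_k\leq C\eta[\zeta]_k\leq C\eta\,\Lambda_i^{k-1/2}\eps_i.
\]
It follows that
\[
|y(t_{i+1})-\phi|_2^2\leq2[y-\zeta]_0[y-\zeta]_1\leq C\eta^2\eps_i^2.
\]
At time $t_{i+1}$ we have $(u-v_{i+1})/\bar v=w-y$. The $L^{p+1}$ norm of this function is at most $C\Lambda_i^{2m}\eps_i$, by the bound on $w$ and \eqref{zeta}. So \eqref{entropy} gives
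\[
\cD(u(t_{i+1}),v_{i+1}(t_{i+1}))\leq C\big(K^{-1}+\eta^2+\Lambda_i^{2m(p+1)}\eps_i^{p-1}\big)\eps_i^2.
\]
By the choice of $\kappa$, the last term in the parentheses is at most $K^{2m(p+1)}\eps_0^{p-1}$. Choosing $K$, $\eta$ and $\eps_*$ in this order, independently of $i$, makes the right side at most $\kappa^2\eps_i^2$. This completes the induction.

Now $t_i\to t_\infty\leq3$, and $\psi_i\to\psi$ in $X$ with $\|\psi\|_X\leq CK^{2m}\eps$. The limit solves \eqref{psi} on $[t_\infty,4]$. By \eqref{ind} and the continuity of $u$ in $L^{p+1}$, the function $v=\bar v(1+\psi)$ equals $u$ at time $t_\infty$. Lemma \ref{stab} then gives $u=v$ on $[3,4]$. Since $R-1=-\p_t\psi/(1+\psi)$, the pointwise estimates follow.

\emph{Step 3. Higher regularity.} Say that $f\in X_{\rm loc}$ if $\varphi f\in X$ for every $\varphi\in C_c^\infty(3,4)$. Suppose that $\p_t^k\psi\in X_{\rm loc}$ for $k\leq l$. Let $\delta_h$ be the backward difference quotient in time, and put $y=\delta_h\p_t^l\psi$. By \eqref{N} if $l=0$, and by the chain rule if $l\geq1$,
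\[
\delta_h\p_t^lN(\psi)=\beta y+e,
\]
where $\|\beta\|_X\leq C\eta$ with $C$ independent of $l$, and $e$ is bounded in $X_{\rm loc}$ as $h\to0$. Equation \eqref{psi} gives
\[
\varphi y=-T(\beta\varphi y+\varphi e)+S\big(\varphi'\,\delta_h\p_t^l(\psi+N(\psi))\big).
\]
The last term is bounded in $X$, because $S$ and $S\p_t=T+pS$ are bounded and $\delta_h$ is the derivative of an average of translations. Absorbing the term with $\beta$, we see that $\varphi y$ is bounded in $X$. The same equation shows that it converges in $X$ as $h\to0$, since $\beta$, $\varphi e$ and the last term do. Thus all time derivatives of $u$ are continuous on $M\times(3,4)$.

Finally, $u=G(u^p-\frac1p\p_tu^p)$, and $G$ gains $2\gamma$ derivatives in the H\"older--Zygmund scale. Differentiating this identity in time and iterating gives smoothness in space. For fixed $\bar v$, the bounds in this step do not depend on $u$.
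\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Suppose the first assertion fails for a sequence of weak flows $u^{(j)}$ and times $T_j$ whose energy drops tend to zero. We may assume that the energies $s^{(j)}$ tend to a constant $s_\infty\geq Y$, uniformly on $[T_j-2/Y,T_j+2/Y]$. By \eqref{diss} and Lemma \ref{slope}, there are times $t_j=T_j-\frac3{2s_\infty}+o(1)$ such that
\[
u_j=s^{(j)}(t_j)^{\frac1{p-1}}u^{(j)}(t_j)
\]
satisfies the hypotheses of Lemma \ref{struwe}. Omitting the index $j$, write $b_i$ and $U_i$ for the bubbles given by that lemma, and put $\bar v=u_\infty+\sum U_i$. This function is positive, since $u_j\not\to0$, and $\|u_j-\bar v\|_{p+1}\to0$.

By Lemma \ref{bubble}, $\bar v^p$ is comparable to $u_\infty^p+\sum b_i^p=P\bar v$, uniformly in $j$. Thus $\bar R$ is bounded. Also $|\bar R-1|_q=\|P\bar v-\bar v^p\|_q\to0$, so $|\bar R-1|_{1/\theta}\to0$. The last inequality of Lemma \ref{bubble} also holds with $u_\infty$ in place of $b_{x,\eps}$, and $b_i\leq C\bar v$. Hence
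\[
G(\bar v^p|\phi|)\leq CG(u_\infty^p|\phi|)+C\sum G(b_i^p|\phi|)\leq C\bar v\,|\phi|_{1/\theta}.
\]
So $\bar v$ satisfies the hypotheses of Proposition \ref{epsreg} with a fixed $K_0$ and with $\eps\to0$.

Transform $u^{(j)}$ to coefficient $1$ by \eqref{rescale}, taking
\[
\lambda'=\lambda^p-s^{(j)}\lambda,\qquad\lambda(t_j)^{p-1}=s^{(j)}(t_j),\qquad\tilde t(t_j)=2.
\]
Then $\lambda^{p-1}\to s_\infty$ uniformly on $[t_j,T_j+2/Y]$. This interval covers $2\leq\tilde t\leq4$, and $\tilde t(T_j)\to\frac72$. Proposition \ref{epsreg} shows that $\tilde u$ is smooth and positive near that time, with $\tilde R\to1$ uniformly. We recover $u^{(j)}$ by normalizing the volume of $\tilde u$, so it is smooth as well, and $R=\lambda^{p-1}\tilde R\to s_\infty$. This is a contradiction.

The second assertion follows because $s(t)$ decreases to a limit, which is at least $Y$.
\end{proof}

\section{Convergence}

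Let $I(u)=\frac12\|u\|^2-\frac1{p+1}\int|u|^{p+1}$. We first state the \L ojasiewicz inequality that we need and deduce convergence from it.

\begin{prop}\label{loj}
Assume \eqref{H} and {\rm(A)}. Let $u_j$ be as in Lemma \ref{struwe}, with $I(u_j)\to I_\infty$. Then there are $\delta\in(0,1]$ and $C$ such that, along a subsequence,
\[
I(u_j)-I_\infty\leq C\|Pu_j-u_j^p\|_*^{1+\delta}.
\]
\end{prop}

\begin{proof}[Proof of the convergence in Theorem \ref{conv}]
Let $s_\infty=\lim s(t)$. We claim that there are $C$ and $\delta>0$ with
\[
s-s_\infty\leq C\|Z\|_2^{1+\delta}
\]
for all large $t$. Otherwise there are $t_j\to\infty$ with $s(t_j)-s_\infty>j\|Z(t_j)\|_2^{1+1/j}$, and then $\|Z(t_j)\|_2\to0$. The functions $u_j=s(t_j)^{1/(p-1)}u(t_j)$ have $I(u_j)=\frac\gamma ns(t_j)^{n/2\gamma}$. Lemma \ref{slope} and Proposition \ref{loj} give a contradiction.

If $s=s_\infty$ at a finite time, the flow is stationary from then on. Otherwise \eqref{diss} yields
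\[
\frac d{dt}(s-s_\infty)^{\frac\delta{1+\delta}}\leq-c\|Z\|_2.
\]
In both cases $\int^\infty\|Z\|_2\,dt<\infty$. So $\rho$ converges in $L^2$, and $u$ converges in $L^{p+1}$. In the proof of Theorem \ref{smooth}, applied to any sequence $T_j\to\infty$, there are now no bubbles. Thus $\bar v=u_\infty$ is a fixed smooth positive solution. The last assertion of Proposition \ref{epsreg} bounds all derivatives of $u(T_j)$, so the convergence is smooth.
\end{proof}

To prove Proposition \ref{loj}, we replace the functions in (A) by positive eigenfunctions. The next lemma holds for $\gamma=1$ as well, with the same proof.

\begin{lem}\label{eigen}
Assume \eqref{H} and {\rm(A)}. For $x\in O$ and small $\eps$ there are functions $\phi_{x,\eps}>0$, continuous in $(x,\eps)$ with values in $H^\gamma$, and potentials $V_{x,\eps}\geq0$, such that
\[
P\phi_{x,\eps}=V_{x,\eps}\phi_{x,\eps},\qquad\|V_{x,\eps}\|_{n/2\gamma}\leq Y_*,\qquad\int\phi_{x,\eps}\leq C\eps^{\frac{n-2\gamma}3},
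\]
and $\|\phi_{x,\eps}-U_{x,\eps}\|\to0$ as $\eps\to0$, uniformly in $x$.
\end{lem}

\begin{proof}
Let $W=|u_{x,\eps}|^{(p-1)/2}$. The compact operator $WGW$ on $L^2$ depends continuously on $W\in L^{n/\gamma}$, and its kernel is positive on $\{W>0\}^2$. By the Perron--Frobenius theorem, its largest eigenvalue $1/\lambda$ is simple and has a nonnegative eigenfunction $h$. Put $V=\lambda W^2$ and $\phi=G(Wh)$, normalized by $\|\phi\|=\|U_{x,\eps}\|$. Then $P\phi=V\phi$, and $\phi$ depends continuously on $(x,\eps)$. Using $u_{x,\eps}$ in the Rayleigh quotient for $\lambda$, we get
\[
\|V\|_{n/2\gamma}=\lambda\|u_{x,\eps}\|_{p+1}^{p-1}\leq E(u_{x,\eps})\leq Y_*.
\]

For large $k$ and small $\eps$, the function $W$ is small in $L^{n/\gamma}$ outside $\Omega=B_{k\eps}(x)$. So, after rescaling, $WGW$ converges in norm to $b^{(p-1)/2}(-\Delta)^{-\gamma}b^{(p-1)/2}$. The largest eigenvalue of this operator is $1$, and it is simple, with eigenfunction $b^{(p+1)/2}$. This gives $\lambda\to1$ and $\|\phi-U_{x,\eps}\|\to0$.

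Finally, apply \eqref{hls} to $\phi=G(V\phi)$ with $r=\frac35(p+1)$, and absorb the contribution from outside $\Omega$. We obtain
\[
\|\phi\|_r\leq C\|\phi\|_{L^r(\Omega)}\leq C\eps^{\frac nr-\frac n{p+1}}=C\eps^{\frac{n-2\gamma}3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{loj}]
Apply Lemma \ref{struwe} and omit the index $j$. We may assume that the centers $x_i$ converge. Put
\[
f=Pu-u^p,\qquad\omega=\sum_{i=1}^L\eps_i^{\frac{n-2\gamma}2},\qquad I_*=\frac\gamma nY_*^{n/2\gamma}.
\]
Then $I_\infty=I(u_\infty)+LI_*$.

\emph{Step 1. The weak limit.} This step is as in \cite{B1}. Suppose that $u_\infty>0$. Let $\cK$ be the span of the solutions of $P\psi=\lambda u_\infty^{p-1}\psi$ with $\lambda\leq p$. Let $\Pi$ be the orthogonal projection onto $\cK$ in $H^\gamma$; it has a smooth kernel. The operator $A=1-pG(u_\infty^{p-1}\,\cdot\,)$ commutes with $\Pi$. It is invertible on $\ker\Pi$, in $C(M)$ and in each $L^r$. The implicit function theorem in $C(M)$ gives an analytic family $u_z>0$, for small $z\in\cK$, such that
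\[
\Pi(u_z-u_\infty)=z,\qquad e_z:=u_z-G(u_z^p)\in\cK,
\]
and $u_z=u_\infty$ at $z=0$. The function $z\mapsto I(u_z)$ is analytic and its gradient is $O(\|e_z\|)$. The finite dimensional \L ojasiewicz inequality gives $\delta\in(0,1]$ with
\begin{equation}\label{fd}
I(u_z)-I(u_\infty)\leq C\|e_z\|^{1+\delta}.
\end{equation}
We take $z=\Pi(u-u_\infty)$, which tends to zero, and claim that
\begin{equation}\label{ez}
\|e_z\|\leq C(\|f\|_*+\omega).
\end{equation}

The function $y=u-u_z$ has $\Pi y=0$ and satisfies $Ay+e_z=G(u^p-u_z^p-pu_\infty^{p-1}y)+Gf$. For each $\eta>0$ and large $j$, the expression in parentheses is bounded in absolute value by $\eta|y|+C_\eta|y|^p$. Fixing $\eta$ small, we obtain
\begin{equation}\label{yr}
\|y\|_r+\|e_z\|\leq C\|G(|y|^p)\|_r+C\|f\|_*\qquad(r=1,\,p).
\end{equation}
For large $k$, the function $y$ is small in $L^{p+1}$ outside $\Omega=\bigcup B_{k\eps_i}(x_i)$. So \eqref{hls} and \eqref{yr} with $r=p$ give
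\[
\|y\|_p\leq C\|y\|_{L^p(\Omega)}+C\|f\|_*\leq C\omega^{1/p}+C\|f\|_*.
\]
Now \eqref{yr} with $r=1$ gives \eqref{ez}. If $u_\infty=0$, we put $\cK=\{0\}$ and $u_z=e_z=0$.

\emph{Step 2. Coercivity.} By stereographic projection, the eigenvalues of $(-\Delta)^\gamma\psi=\lambda b^{p-1}\psi$ are those of the operator $P_\gamma$ on the sphere, divided by the lowest one. The eigenvalues not exceeding $p$ are $1$ and $p$. Their eigenspaces are spanned by $b$ and its $n+1$ derivatives under translation and dilation, which we call $\psi_0,\dots,\psi_{n+1}$. Let $f_{il}\in L^q(M)$ be the function whose rescaling in the $i$-th frame is $b^{p-1}\psi_l$, cut off outside a fixed small ball around $x_i$. Let $\cK'$ be the span of $\cK$ and the functions $Gf_{il}$. The Gram matrix of these generators, with a fixed basis of $\cK$, converges to an invertible block diagonal matrix.

Let $\beta$ be the maximum of $p\int u^{p-1}w^2$ over $w\perp\cK'$ with $\|w\|=1$. We claim that $\limsup\beta<1$. Otherwise we may assume that $\beta\to\beta_\infty\geq1$. A maximizer satisfies $\beta w=pG(u^{p-1}w)+w'$ with $w'\in\cK'$ bounded. Its limit $\hat w$ in the $i$-th frame is orthogonal to all the $\psi_l$, and satisfies $\beta_\infty\hat w=p(-\Delta)^{-\gamma}(b^{p-1}\hat w)$ modulo their span. Hence $\hat w=0$. In the same way, the weak limit of $w$ on $M$ vanishes by the definition of $\cK$. Lemma \ref{struwe} and Rellich's theorem now give $\int u^{p-1}w^2\to0$, a contradiction.

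It follows that for large $j$, every $w$ with $\int wf_{il}=0$ for all $i,l$ satisfies
\begin{equation}\label{coer}
\|w\|^2-p\int u^{p-1}w^2\geq c\|w\|^2-C\|\Pi w\|^2.
\end{equation}

\emph{Step 3. The choice of bubbles.} For parameters $(\alpha_i,\xi_i,\lambda_i)$ near $(1,0,1)$, put
\[
B=\sum_{i=1}^L\alpha_i\phi_i,\qquad\phi_i=\phi_{\exp_{x_i}(\eps_i\xi_i),\,\lambda_i\eps_i},\qquad w=u-u_z-B.
\]
The $L(n+2)$ numbers $\int wf_{il}$ depend continuously on the $L(n+2)$ parameters. As $j\to\infty$ they converge uniformly to
\[
\int_{\R^n}\Big(b(\xi)-\alpha_i\lambda_i^{-\frac{n-2\gamma}2}b\big((\xi-\xi_i)/\lambda_i\big)\Big)b^{p-1}\psi_l\,d\xi.
\]
This limit map has a nondegenerate zero where every triple equals $(1,0,1)$. By degree theory we may choose parameters converging to that point such that $\int wf_{il}=0$ for all $i,l$. Then $\|w\|\to0$. Moreover $\Pi w=-\Pi B$, and Lemma \ref{eigen} gives
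\[
\|\Pi w\|\leq C\int B\leq C\omega^{2/3}.
\]
Since $I''$ is uniformly continuous on bounded sets,
\[
I(u_z+B)=I(u)-\langle f,w\rangle+\frac12\Big(\|w\|^2-p\int u^{p-1}w^2\Big)+o(\|w\|^2).
\]
With \eqref{coer}, this yields
\begin{equation}\label{red}
I(u)\leq I(u_z+B)+C\|f\|_*^2+C\|\Pi w\|^2.
\end{equation}

\emph{Step 4. The energy of $u_z+B$.} Let $V_i$ be the potential of $\phi_i$, and let $V=\max_iV_i$. As the $\phi_i$ are positive, $PB\leq VB$. Young's inequality therefore gives
\[
I(B)\leq\int\Big(\frac12VB^2-\frac{B^{p+1}}{p+1}\Big)\leq\frac\gamma n\int V^{n/2\gamma}\leq LI_*.
\]
If $u_\infty=0$, then $\Pi=0$ and \eqref{red} finishes the proof.

If $u_\infty>0$, we have the identity
\[
I(u_z+B)=I(u_z)+I(B)+\int BPe_z-\int_M\int_0^B\big((u_z+\tau)^p-u_z^p-\tau^p\big)\,d\tau\,d\mu_0.
\]
The inner integral is nonnegative, and is at least $cB^p$ where $B\geq u_z$. For large $j$ we have $B\geq c\eps_i^{-(n-2\gamma)/2}$ on half of the ball $B_{\eps_i}(x_i)$, by Lemma \ref{eigen}. So the double integral is at least $c\omega$. Also $|\int BPe_z|\leq C\|e_z\|\omega^{2/3}$. Combining these bounds with \eqref{fd}, \eqref{ez} and \eqref{red}, we find
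\[
I(u)-I_\infty\leq C\|f\|_*^{1+\delta}+C\omega^{1+\delta}+C\omega^{4/3}-c\omega.
\]
Since $\omega\to0$, the proposition follows.
\end{proof}

\section{Test functions}

We complete the proof of Theorem \ref{conv} by verifying (A). In case (2) it suffices to take the extremal functions of the sphere.

\begin{proof}[Proof of {\rm(A)} in case {\rm(3)}]
Condition (A) is unchanged by a conformal change of $g_0$, up to multiplying $\eps$ by a continuous positive function of $x$. So we may assume that $g_0$ is flat near the given point. Let $f$ equal $b_{x,\eps}^p$ on a fixed small ball around $x$ and vanish elsewhere. Then $\int f\geq c\eps^{(n-2\gamma)/2}$ and $\|f\|_q^q\leq Y_*^{n/2\gamma}$. The hypothesis gives
\[
\int fGf\geq Y_*^{n/2\gamma}-C\eps^n+c\eps^{n-2\gamma}\geq Y_*^{n/2\gamma}
\]
for small $\eps$. By H\"older's inequality, $E(Gf)\leq\|f\|_q^2\big/\int fGf\leq Y_*$. By Lemma \ref{bubble}, we may take $u_{x,\eps}=Gf$.
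\end{proof}

In case (1) we use the test functions of Brendle. Their construction gives the following statement: \emph{for a closed manifold of dimension $n\geq3$ and positive Yamabe constant, {\rm(A)} holds for the conformal Laplacian, that is, for $\gamma=1$.} This is \cite[Appendix B]{B1} for $3\leq n\leq5$ and \cite{B2} for $n\geq6$, the round sphere being trivial. The test functions are built from conformal normal coordinates and the Green's function at $x$, and depend continuously on $(x,\eps)$. The additional hypothesis in \cite{B2} serves only to invoke the positive mass theorem, which is available in all dimensions \cite{SY,BW}.

\begin{proof}[Proof of {\rm(A)} in case {\rm(1)}]
Let $R_*$ be the curvature $R_\gamma$ of the unit sphere, so that $Y_*=R_*|\mathbb S^n|^{2\gamma/n}$. If $g\in[g_0]$ has scalar curvature $n(n-1)\kappa>0$, then
\begin{equation}\label{total}
\int_MR_\gamma^g\,d\mu_g\leq R_*\int_M\kappa^\gamma\,d\mu_g.
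\end{equation}
For $1<\gamma<2$ this is Proposition \ref{bochner}. For $\gamma=2$ it follows from the formula $R_2=\frac{n-4}2(-\Delta J-2|A|^2+\frac n2J^2)$, where $A$ is the Schouten tensor, $J=\frac n2\kappa$ is its trace, and $|A|^2\geq J^2/n$.

Suppose that $g=\phi^{4/(n-2)}g_0$, where $P_1^{g_0}\phi=V\phi$ and $\phi,V$ are smooth and positive. Then $\frac{n(n-2)}4\|\kappa\|_{L^{n/2}(g)}=\|V\|_{n/2}$. So \eqref{total} and H\"older's inequality give
\begin{equation}\label{transfer}
E\big(\phi^{\frac{n-2\gamma}{n-2}}\big)\leq Y_*\Big(\frac{\|V\|_{n/2}}{Y_1(\mathbb S^n)}\Big)^\gamma,\qquad Y_1(\mathbb S^n)=\tfrac{n(n-2)}4|\mathbb S^n|^{2/n}.
\end{equation}
The same holds for any nonnegative $V\in L^{n/2}$ and positive solution $\phi\in H^1$, and in particular $\phi^{\frac{n-2\gamma}{n-2}}\in H^\gamma$. To see this, approximate $V$ by smooth positive potentials, and use the continuity of the first eigenvalue and eigenfunction together with the lower semicontinuity of $\|\cdot\|$.

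Now let $\phi_{x,\eps}$ be given by Lemma \ref{eigen} for $\gamma=1$, and put $u_{x,\eps}=c\,\phi_{x,\eps}^{(n-2\gamma)/(n-2)}$. The power map is uniformly continuous from the nonnegative functions in $L^{2n/(n-2)}$ to $L^{p+1}$. For a suitable $c$ it takes the bubble of order $1$ to the bubble of order $\gamma$. By \eqref{transfer}, $E(u_{x,\eps})\leq Y_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We only have to check \eqref{H}. For $\gamma=2$ it is proved in \cite{GM}. For $1<\gamma<2$, Case and Chang \cite[Section 7]{CC} prove that $P$ is positive definite. They also prove that a smooth $u\not\equiv0$ with $Pu\geq0$ is positive and defines a metric of positive scalar curvature. Thus $u^{(n-2)/(n-2\gamma)}$ is a supersolution for the conformal Laplacian, and the weak Harnack inequality gives
\[
\min u\geq c\int u=c\int(G1)\,Pu\geq c'\int Pu.
\]
Letting $Pu$ approach a point mass, we obtain $G\geq c'$.
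\end{proof}

\appendix
\section{An elliptic estimate for the total curvature}

We compare the gradient of the scattering solution with that of its hyperbolic model. Comparisons of this kind through a pseudo-radial function are familiar for static metrics; see \cite{BM}. For other comparison theorems for $P_\gamma$, see \cite{WZ,Zhou}.

\begin{prop}\label{bochner}
Let $M$ be the conformal infinity of a Poincar\'e--Einstein manifold $(X^{n+1},g_+)$, with ${\rm Ric}=-ng_+$, and let $1<\gamma<\min\{2,\frac n2\}$. Then \eqref{total} holds for every metric $g$ in the conformal class with scalar curvature $n(n-1)\kappa>0$.
\end{prop}

\begin{proof}
Put $\sigma=\frac n2-\gamma$ and $\lambda=\sigma(n-\sigma)$, and let $x$ be the geodesic defining function of $g$. The spectrum of $-\Delta_{g_+}$ is $[n^2/4,\infty)$ by \cite{Lee}. So there is a positive solution of $\Delta v+\lambda v=0$ with the expansion \cite{GZ}
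\begin{equation}\label{exp}
v=x^\sigma\big(1-c_1\kappa x^2+c_2R^g_\gamma x^{2\gamma}+o(x^{2\gamma})\big),\qquad c_1=\frac{n\sigma}{8(\gamma-1)},\quad c_2=\frac{\Gamma(-\gamma)}{4^\gamma\Gamma(\gamma)}.
\end{equation}
The expansion may be differentiated, and $c_1,c_2>0$. Let $w=\log v$ and $h=|\nabla w|$. Case and Chang \cite[Section 6]{CC} show that $v^{2/\sigma}g_+$ has positive scalar curvature when $\gamma>1$ and $\kappa>0$. This scalar curvature equals $n(2\gamma-1)v^{-2/\sigma}(1-h^2/\sigma^2)$, so $h<\sigma$.

\emph{The model.} On hyperbolic space with the round boundary metric, $h$ is a function $H(r)$ of the distance to the center, and
\begin{equation}\label{ric}
H'=\lambda+H^2-nH\coth r,\qquad H(0)=0.
\end{equation}
It is analytic in $\tau=\tanh r\in[0,1)$. Its Taylor coefficients satisfy $(n+1)a_1=\lambda$ and
\[
(n+k)a_k=(k-2)a_{k-2}+\sum_{i+l=k-1}a_ia_l\qquad(k\geq2),
\]
so they are nonnegative. By Pringsheim's theorem the series converges on $[0,1)$. Hence $H'>0$, and
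\begin{equation}\label{mono}
\sinh^2r\,\frac{H'}H=\tau\,\frac{\sum ka_k\tau^k}{\sum a_k\tau^k}\quad\text{is increasing in }r.
\end{equation}
Since $H(\infty)=\sigma$, we can define a function $r\geq0$ on $X$ by $H(r)=h$.

\emph{A divergence inequality.} Where $h>0$, put $e=-\nabla w/h$, $\xi=\nabla r-e$ and $z=\langle\xi,e\rangle$. We have $\Delta w=-\lambda-h^2$ and $\nabla^2w(e,\cdot)=-dh$. By \eqref{ric}, the trace of $\nabla^2w$ on $e^\perp$ is $H'z-nH\coth r$. Bochner's formula and the Cauchy--Schwarz inequality on $e^\perp$ give
\[
h\Delta h\geq H'^2(|\xi|^2-z^2)+\tfrac1n(nH\coth r-H'z)^2+2H^2H'(1+z)-nH^2.
\]
Put $A=H'-HH''/H'$. From $H\xi=\nabla w+\frac H{H'}\nabla h$ we get
\[
\Div(H\xi)=-\lambda-H^2+\frac{h\Delta h}{H'}+A(1+2z+|\xi|^2).
\]
When the previous inequality is inserted, the terms free of $\xi$ cancel, by \eqref{ric} and its derivative. There remains
\[
\Div(H\xi)\geq2(H^2+A-H\coth r)z+A|\xi|^2.
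\]
Let $W=(\sinh r\,H'/H)^2$, so that $HW'/W=2H\coth r-2A$. The vector field $\mathcal Y=v^2WH\xi$ then satisfies
\[
\frac{\Div\mathcal Y}{v^2W}=\Div(H\xi)-2H^2z+(2H\coth r-2A)(z+|\xi|^2)\geq(2H\coth r-A)|\xi|^2.
\]
The coefficient $2H\coth r-A$ is $H$ times the logarithmic derivative of the function in \eqref{mono}. So $\Div\mathcal Y\geq0$.

\emph{The flux.} Near the compact set $\{h=0\}$ we have $|\nabla r|\leq C$ and $|\mathcal Y|\leq Cr$. A cutoff in $r$ at scale $\delta$ therefore produces an error bounded by $C\,{\rm vol}\{\delta<r<2\delta\}$, which tends to zero. Hence the outward flux of $\mathcal Y$ through each small level set of $x$ is nonnegative.

Apply \eqref{exp} on $X$ and on the model, where the defining function is $\hat x=2e^{-r}$. The relation $H(r)=h$ becomes
\[
\hat x^2=\kappa x^2+\frac{\gamma c_2}{c_1}\big(R_*\kappa^\gamma-R^g_\gamma\big)x^{2\gamma}+o(x^{2\gamma}).
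\]
The outward unit normal is $-x\p_x$, and its inner product with $e$ is $1+O(x^6)$. So the normal component of $\xi$ is
\[
\frac{\gamma(\gamma-1)c_2}{c_1\kappa}\big(R_*\kappa^\gamma-R^g_\gamma\big)x^{2\gamma-2}+o(x^{2\gamma-2}).
\]
Furthermore $v^2WH\sim16c_1^2\sigma^{-1}\kappa\,x^{2\sigma+2}$, and the area element is asymptotic to $x^{-n}d\mu_g$. As $x\to0$, the flux thus tends to a positive multiple of $\int_M(R_*\kappa^\gamma-R^g_\gamma)\,d\mu_g$.
\end{proof}

\end{document}
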